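\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\I}{\operatorname{Id}}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\la}{\lambda}

\begin{document}
\title[The Onsager exponent for helicity]{The Onsager exponent for helicity: an iteration up to Lipschitz regularity}
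\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given $1/2<\alpha<2/3$, we show that every smooth function of time is the helicity of a $C^\alpha$ weak solution of the unforced, incompressible Euler equations on $\T^3$. Since helicity is conserved for $\alpha>2/3$, this determines its Onsager exponent. The proof rests on an energy-conserving iteration for the planar equations which converges in $C^\alpha$ for any given $\alpha<1$, and on a pressure which is non-constant along a connected critical set.
\end{abstract}
\maketitle

\section{Introduction}

Smooth solutions $\mathbf u:[0,1]\times\T^3\to\R^3$ of the Euler equations
\begin{equation}\label{euler}
\begin{cases}\pa_t\mathbf u+\div(\mathbf u\otimes\mathbf u)+\na p=0,\\ \div\mathbf u=0\end{cases}
\end{equation}
have two quadratic invariants: the kinetic energy and the helicity
\[
H(\mathbf u)=\int_{\T^3}\mathbf u\cdot\curl\mathbf u,
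\]
which measures the linking of vortex lines \cite{Moffatt}. The integral is defined by duality for $\mathbf u\in H^{1/2}$, hence for $\mathbf u\in C^\alpha$ with $\alpha>1/2$. Weak solutions are understood in the distributional sense.

For the energy, Onsager \cite{Onsager} predicted the threshold $\alpha=1/3$. Conservation above it was proved by Constantin, E and Titi \cite{CET}. Failure below it was proved by Isett \cite{Isett}, following the program of De Lellis and Sz\'ekelyhidi \cite{DLS} (see also \cite{BDSV,NV}), and in two dimensions by Giri and Radu \cite{GR}.

The flux of helicity contains one more derivative, and the expected threshold is $2/3$. Conservation above this exponent is known. Indeed, Cheskidov, Constantin, Friedlander and Shvydkoy \cite{CCFS} proved it in $L^3_tB^{2/3}_{3,c(\mathbb N)}\cap L^\infty_tH^{1/2}$ (see also \cite{Chae,DeRosa}). In the opposite direction, Buckmaster and Vicol \cite[Conjecture 2.7]{BV} asked for a solution in $C_tH^{1/2}$ with non-constant helicity. The closest result is due to Giri, Kwon and Novack \cite{GKN}, who prescribe a generalized helicity for solutions in $C_tH^\beta$, $\beta<1/2$. We prove the following.

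\begin{thm}[\textbf{Main Theorem}]\label{main}
Let $1/2<\alpha<2/3$ and $h\in C^\infty([0,1])$. There is a weak solution $\mathbf u\in C^\alpha([0,1]\times\T^3)$ of \eqref{euler} such that $H(\mathbf u(t))=h(t)$ for all $t$.
\end{thm}

Our solutions have the form $\mathbf u=(v,\theta)(t,x_1,x_2)$, where $v$ solves the planar equations and transports $\theta$. Their helicity is a fixed multiple of $\langle\theta,\curl v\rangle$. Theorem \ref{main} is therefore the case $\beta=\alpha$ of the next statement, in which $\alpha$ may be arbitrarily close to $1$.

\begin{thm}\label{planar}
Let $\alpha,\beta\in(0,1)$ satisfy $\alpha+\beta>1$ and $2\alpha+\beta<2$, and let $h\in C^\infty([0,1])$. There are a weak solution $v\in C^\alpha([0,1]\times\T^2)$ of the Euler equations and a weak solution $\theta\in C^\beta([0,1]\times\T^2)$ of $\pa_t\theta+\div(v\theta)=0$ such that $\langle\theta(t),\curl v(t)\rangle=h(t)$.
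\end{thm}

The first inequality serves to define the pairing. The second is sharp, since the commutator estimate of \cite{CET} bounds the flux through the scale $\ell$ by $\ell^{2\alpha+\beta-2}$. We do not treat the endpoint.

The solutions above conserve energy, so they cannot come from a scheme which switches oscillations on and off at will. We instead keep a local energy balance at every stage, as was done below the exponent $1/3$ in \cite{IsettLEI,DLK}. A stage replaces the vorticity by a gas of small, fast vortices, which store energy and exchange forces through an irrotational ambient flow. The vortices are steered by waves which draw their energy from an internal shear. The Lipschitz norm grows by a factor $S$, while the error drops by \emph{any} prescribed power of $S$. This is why the iteration converges up to the exponent $1$. The exponent $2/3$ comes from a separate, geometric constraint on the level sets of $\theta$.

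Several ingredients have antecedents. The pressure is modelled on Whitney's function \cite{Whitney}, and the possibility that Kelvin's theorem fails on fractal loops was studied by Eyink \cite{Eyink}. Moving vortices were used in convex integration by Bru\`e, Colombo and Kumar \cite{BCK}. Interactions are separated by disjoint temporal profiles as in \cite{CL,GR}. High-order expansions of concentrated vortices appear in \cite{Gallay,DDMW}. Our waves grow by the Orr mechanism \cite{Orr}. Their nesting is related to the echo chains of \cite{BM,DM} and to the cascade of phases of \cite{Cheverry}.

Section \ref{sec:main} states the iterative proposition, derives theorem \ref{planar} from it, and outlines one stage. Section \ref{sec:gas} constructs the gas. Section \ref{sec:fill} completes the stage, assuming a lemma on a single vortex, which is proved in section \ref{sec:orr}. Two elementary tools are recorded in the appendices.

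\section{The main iterative proposition}\label{sec:main}

From now on all velocity fields are planar and divergence-free. Let $J$ be the rotation by $\pi/2$. We write $\na^\perp=J\na$, $x\times a=Jx\cdot a$, $(\na u)_{ij}=\pa_ju_i$, $(\div R)_i=\pa_jR_{ij}$, and
\[
\E(u,p)=\pa_tu+u\cdot\na u+\na p,\qquad D_u=\pa_t+u\cdot\na,\qquad
\|F\|_{k,S}=\max_{j\le k}S^{-j}\|D_u^jF\|_{L^\infty}.
\]
The index $S$ is omitted when it equals $1$.

\subsection{Parameters, inductive assumptions, main proposition}
Fix an integer $N$. A smooth force $f$ is \emph{balanced} for $u$ if it comes with a smooth matrix field $R$, scalars $s,e$ and vectors $\mu,\varphi$ such that
\begin{equation}\label{balanced}
f=\div R,\qquad R_{21}-R_{12}=D_us+\div\mu,\qquad R:\na u=D_ue+\div\varphi .
\end{equation}
Thus $f$ only redistributes momentum, angular momentum and energy. Its \emph{size} is
\[
[f]_S=\|(f,R,\mu,\varphi)\|_{N-1,S}+\|(s,e)\|_{N,S},
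\]
and its \emph{support} is the union of the supports of these six fields.

We state the proposition at unit scale, for $t\ge t_0$, on a square torus whose side is a multiple of a large integer $B$. Let $G$ be a proper subset which is a union of closed squares of the $B$-grid. We assume that $G$ never occupies exactly two opposite squares at a vertex. Using the maximum norm, let $G^-=\{\dist(\cdot,G^c)\ge B/10\}$, and let $G^+$ and $G^{++}$ be the neighbourhoods of $G$ of radii $B/20$ and $B/10$.

All four sets are moved by a smooth shear $Y_t(x)=x+a(t,x_2)e_1$, whose velocity is denoted by $u_0$. We assume that $|\pa_2^ja|\le A_j$ for $j\ge1$, and that $Y_t$ is locally a translation outside $G^-$. The inductive assumptions are:
\begin{enumerate}[(H1)]
\item $u$ is smooth, $u=u_0$ outside $G^-$, and $\|\na u\|_N\le1$.
\item $\E(u,p)=f+f_{\rm ext}$, where the distribution $f_{\rm ext}$ vanishes on $G^+$, and $f$ is balanced for $u$, is supported in $G^{++}$, and has $[f]\le1$.
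\item Outside $G^-$, the size of $f$ and the quantities $|\na^iD_u^jf|$, $i,j\le N$, are at most $\delta$.
\end{enumerate}

\begin{prop}\label{prop}
For every $N_0$ there is $N$ such that, for every sequence $(A_j)$, there are $S\ge2$, $B\in\mathbb N$ and $\delta>0$ with the following property. If {\rm(H1)--(H3)} hold, then for $t\ge t_0+3$ there are a smooth $u'$, equal to $u_0$ outside $G^+$, and a pressure $p'$ such that $\E(u',p')=f'+f_{\rm ext}$. The force $f'$ is balanced for $u'$ and is supported within distance $B$ of $G$. With norms taken along $u'$,
\[
|u'-u|\le S,\qquad\|\na u'\|_{N,S}\le S,\qquad[f']_S\le S^{-N_0}.
\]
\end{prop}

The constants do not depend on $G$ or on the size of the torus.

\subsection{Proof of the main theorem}
By scaling we may take $\T^2=(\R/12\mathbb Z)^2$. The iteration starts from the following configuration.

\begin{lem}\label{wall}
Let $\alpha,\beta\in(0,1)$ and $2\alpha+\beta<2$. There are $\theta\in C^\beta(\T^2)$, a smooth $g(x_2)$, a continuous $p^*$ and a continuous symmetric tensor $T$ with the following properties, where $\Sigma=\supp\na\theta$.
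\begin{enumerate}[(i)]
\item $\Sigma$ lies in the open strips $\{|x_2|<1\}$ and $\{5<x_2<7\}$. Across the first, $\theta$ passes from $0$ to $1$, and $g=1$ there. In the second, $\theta$ depends only on $x_2$, $g=0$ and $T=0$.
\item $ge_1+\na p^*=\div T$.
\item $T$ vanishes on $\Sigma$ and is smooth elsewhere, with $|\na^jT|\lesssim_j\dist(\cdot,\Sigma)^{2\alpha-j}$.
\end{enumerate}
\end{lem}

\begin{proof}
For small $r$, take integers $n_1\ge r^{-\beta}$ and $n_2\ge r^{-2\alpha}$ comparable to these bounds, with $4\mid n_2$. Then $n_1n_2=o(r^{-2})$. A lattice in the coordinates $(|z|^2,\arg z)$ provides $n_1n_2/4$ quadruples $\{\pm z,\pm z'\}$ with $|z|^2+|z'|^2=1/4$, all points being $10r$ apart. Divide the quadruples into $n_1$ groups of $n_2$ points. Define $c_0$ by $c_0(1-r^2)=1/16$, and put $q_z(x)=(|x-z|^2/2+c_0r^2)/n_2$. For every group,
\begin{equation}\label{group}
\sum_zq_z(x)=|x|^2/2+c_0 .
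\end{equation}

Let $\chi$ increase smoothly from $0$ to $1$, with $\supp\chi'\subset(-1/2,1/2)$. Our model is the triple
\[
(\theta_0,P_0,F_0)=\big(\chi(x_2),\ \chi(x_1),\ \chi(x_1)(|x|^2/2+c_0)\big).
\]
To a triple $(\theta,P,F)$ we attach the tensor $P\I-\operatorname{cof}\na^2F$, whose divergence is $\na P$. For the model it vanishes when $|x_1|\ge1/2$.

We modify the model inside $Q=(-1,1)^2$. First change $\theta_0$ in $\{|x_1|<7/8,\ |x_2|<1/2\}$, so that for $|x_1|\le3/4$ it is a staircase of $n_1$ thin rescaled copies of $\chi(x_2)$. Place $n_2$ disjoint, correspondingly rescaled copies of $Q$ along each step. Two ordered families of disjoint closed squares in $Q$ are related by a compactly supported diffeomorphism which is a homothety near each square. We use one to carry the squares of the $i$-th step to the squares $z+rQ$, with $z$ in the $i$-th group. This gives $\theta_1$.

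Number the steps, and the squares of each step, from $0$. Near the $l$-th square of the $i$-th step, with $\xi=(x-z)/r$, we have $\theta_1=(i+\theta_0(\xi))/n_1$, and we set
\[
P_1=\frac{l+P_0(\xi)}{n_2},\qquad F_1=\sum_{z'\text{ before }z}q_{z'}+\frac{r^2}{n_2}F_0(\xi).
\]
Near the remaining pieces of $\supp\na\theta_1$, continue $P_1$ as a constant and $F_1$ as a polynomial. By \eqref{group} the steps agree where they merge, and they agree with the model near $\pa Q$. Extend $P_1,F_1$ smoothly to $Q$, keeping the model near $\pa Q$. Outside the small squares, the attached tensor vanishes near $\supp\na\theta_1$.

Repeat this substitution in each small square, and so on. The $n$-th change of $\theta$ has size $O(n_1^{-n})$ and gradient $O(n_1^{-n}r^{-n})$, so $\theta$ converges to a function in $C^\beta$. The functions $P$ and the attached tensors $T'$ converge uniformly. Between the squares of generations $n$ and $n+1$ we have $|\na^jT'|\lesssim n_2^{-n}r^{-nj}$. By self-similarity, $\dist(\cdot,\supp\na\theta)\sim r^n$ on the support of $T'$ in this region. This gives (iii) locally.

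Extend $\theta,T'$ periodically in $x_1$, and $P$ by $P(x+12e_1)=P(x)+1$. Then $12P-x_1$ is periodic in $x_1$, and
\[
e_1+\na(12P-x_1)=\div(12T').
\]
Cut off $1$, $12P-x_1$ and $12T'$ in the two strips $2<|x_2|<4$ to get $g,p^*,T$. The error in (ii) is smooth and supported in these strips. Its horizontal mean in each strip is removed by changing $g$ there. The two vertical means are opposite, and are removed by adding a constant to $12P-x_1$ before cutting off.

A mean-zero field supported in a periodic strip is the divergence of a symmetric tensor supported there: integrate the zero mode in $x_2$, and solve for $T_{12}$ and then $T_{11}$ in the other $x_1$-modes. This gives (ii). Finally, let $\theta$ return from $1$ to $0$ in $5<x_2<7$.
\end{proof}

\begin{proof}[Proof of theorem \ref{planar}]
Extend $h/12$ to a function $\bar h\in C_c^\infty(\R)$. Let $u_0=\bar h(t)g(x_2)e_1$, and let $Y_t$ be its flow. Transport $\theta$ by $Y_t$, and translate $p^*,T$ with velocity $\bar he_1$. Then
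\[
\E(u_0,\bar h'p^*)=\div(\bar h'T).
\]
All magnifications of $Y_t$ satisfy common bounds $(A_j)$. Apply proposition \ref{prop} with $N_0=4+3/(1-\alpha)$, and put
\[
\Lambda=\lceil S^{1/(1-\alpha)}\rceil,\qquad\ell_q=\ell_0\Lambda^{-q},\qquad S_q=V\ell_0^{-1}\Lambda^{(1-\alpha)q}.
\]
Here $V$ is large, and then $\ell_0$ is small, with $4/(B\ell_0)\in\mathbb N$. At stage $q$ the units of length and time are $\ell_q$ and $S_q^{-1}$.

To define $G_q$, take the squares of the $3B\ell_q$-grid which meet $\{\dist(\cdot,\Sigma)\ge100B\ell_q\}$, and enlarge each by $B\ell_q$ on all sides. No contact at a single vertex can occur. Let $\kappa_q$ be a cut-off at scale $\ell_q$, equal to $1$ on $G_q^+$, supported in $G_q^{++}$ and transported by $Y_t$. We construct $u_q$ satisfying (H1)--(H3) with $f_{\rm ext}=\div((1-\kappa_q)\bar h'T)$.

For $q=0$, take $R=\kappa_0\bar h'T$ and $s=\mu=\varphi=0$, and obtain $e$ by integrating $R:\na u_0$ along trajectories. The function $e$ is smooth, bounded and supported where $g'\ne0$. Hence (H1) and (H2) hold for large $V$, and (H3) follows from lemma \ref{wall}(iii) for small $\ell_0$.

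Given $u_q$, let $u_{q+1}$ be the field provided by the proposition. Since $\Lambda^{1-\alpha}\ge S$, (H1) holds in the new units. In these units $[f']\le\Lambda^3S^{-N_0}\le1/2$, and $f'$ is supported in $G_{q+1}^-$. We add to it the force $\div((\kappa_{q+1}-\kappa_q)\bar h'T)$. This stress is symmetric and supported where $\na u_{q+1}=0$, so the force is balanced. By lemma \ref{wall}(iii), its size and the derivatives in (H3) are at most
\[
C\frac{\ell_q^{2\alpha}}{(S_{q+1}\ell_{q+1})^2}\le C'\ell_0^{2\alpha},
\]
with $C'$ independent of $q$ and $\ell_0$. The induction therefore closes for small $\ell_0$. If we start at $t=-1$ and arrange that $\sum3S_q^{-1}<1$, all fields are defined for $t\ge0$.

The increment $u_{q+1}-u_q$ has size $O(\Lambda^{-\alpha q})$ and gradient $O(\Lambda^{(1-\alpha)q})$. Thus $u_q$ is bounded in $L^\infty_tC^\alpha_x$ and converges uniformly to a field $v$. The stresses of both forces tend uniformly to zero, so $v$ is a weak solution. It is then $C^\alpha$ in time as well (see \cite{IsettTime} or \cite{BDSV}).

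Each $u_q$ equals $u_0$ near $\Sigma$. It therefore transports $\theta$, and
\[
\langle\theta,\curl u_q\rangle=-\langle\na^\perp\theta,u_0\rangle=12\bar h=h\quad\text{on }[0,1].
\]
Both facts pass to the limit, the second because $\alpha+\beta>1$.
\end{proof}

\subsection{Heuristic outline of the iteration stage}
Any stage must violate Kelvin's theorem. We confine this violation to small regions in which there is a strong shear.

First, the vorticity is collected into discs. These slip relative to the fluid so as to reproduce the effect of $f$. Each disc is left with a net force, torque and power. Since $f$ is balanced, these can be cancelled by exchanges between neighbours, which we produce with oscillating multipoles.

Each disc is then filled with a rapidly rotating cluster of vortices. For these vortices, the required multipoles and changes of energy are small, slow perturbations.

Finally, the perturbations are produced by the Reynolds stress of a wave in a shear layer. Over $K$ shear times, such a wave passes from frequency $K\la$ to frequency $\la$ and back. It is created and removed by two further waves, which peak near the frequency $K\la$. After $m$ generations the remaining force is $O(K^{-m})$. All these waves have bounded vorticity and use the same shear, so the loss in the Lipschitz norm is a power of $K$ which does not depend on $m$.

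\section{The gas step}\label{sec:gas}

Assume (H1)--(H3) with $N$ large and $\delta=B^{-N}$. Implicit constants in this section depend on $N$ and $(A_j)$, but not on $B$. Here and below, a constant $C$ \emph{in an exponent} is absolute. A quantity is \emph{tiny} if it is $O(B^{C-N})$, together with $N$ material derivatives for a velocity and $N-1$ for a force. We use the Bogovskii operator $\cB$ and the other facts of appendix \ref{app:kernel}.

\subsection{Preliminary: mollification}
Call $F$ \emph{tame of order $k$} if, for every trajectory $X$ of $u$, the function $F(t,X(t)+x)$, $|x|\le1$, and each of its spatial derivatives have $k$ bounded time derivatives. For a velocity field we first subtract $\dot X$. If $\|F\|_k\lesssim1$ and $k\le N$, then the convolution of $F$ with a test function is tame of order $k$.

Let $u_*,p_*$ be the convolutions of $u,p$ with a radial mollifier $\varrho$ at unit scale. Then $u_*$ is tame of order $N$. Away from the boundary of $G^+$ and inside it,
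\[
f_*:=\E(u_*,p_*)=f*\varrho-\div\big((u\otimes u)*\varrho-u_*\otimes u_*\big)
\]
is tame of order $N-1$. The kernel $k=\Delta^{-1}(\varrho-\delta_0)$ has compact support, and $\na k$ is odd. With $\omega=\curl u$, we have
\[
u_*-u=\na^\perp(k*\omega),\qquad(p_*-p)(x)=\int\na k(x-y)\cdot\big(f(y)-D_uu(y)+D_uu(x)\big)\,dy .
\]
Consequently, in the same region,
\begin{equation}\label{moll}
\|k*\omega\|_N+\|u_*-u\|_N+\|p_*-p\|_{N-1}\lesssim1 .
\end{equation}

\subsection{Quantization of the vorticity}
Write $\cL_um=D_um+(\na u)^Tm$. Then $\cL_u\na\Phi=\na D_u\Phi$ and $\curl\cL_um=D_u\curl m$.

\begin{lem}\label{quant}
Let $B$ be a large multiple of a suitable integer $L$. There are $c\sim1$ and curves $X_i(t)$ in $G$ which are $100c$-separated and $O(1)$-dense in $G$. Their positions relative to nearby trajectories have $N+1$ bounded derivatives. Let $\rho_i$ be a fixed radial bump of mass one, centred at $X_i$ and of radius $c$. There are bounded charges $\gamma_i(t)$ with tiny $\dot\gamma_i$, fields $m,\pi_1$ which are supported in $G$ and tame of orders $N,N-1$, and a tiny force $F_0$ such that, near $G$,
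\begin{align}
\curl(u_*+m)&=\sum_i\gamma_i\rho_i,\label{q1}\\
\cL_{u_*}m+\na\pi_1+f_*&=F_0+\sum_i\gamma_i\rho_iJ(u_*-\dot X_i).\label{q2}
\end{align}
\end{lem}

\begin{proof}
Let $L$ be a large even integer and $\gamma=L^2$. At the times $t_0+j$, $j\ge0$, identify the torus with its reference copy through $Y_t$, and divide $G$ into cells of side $L$. Each cell at distance at least $2$ from $G^-$ will contain two distinguished particles, its \emph{hosts}, with charges of modulus at most $\gamma+1$. Every other particle has a constant charge within $1$ of $\pm\gamma$.

\emph{Standard states.} In a standard state there is a particle at the centre of each unit square. The signs form a checkerboard, except at no more than $100$ sites per cell. Moreover \eqref{q1} holds, $m$ vanishes near $\pa G$, and $|m|\le C_*\gamma$ with $C_*$ independent of $L$.

Suppose that charges are arranged in this way. Suppose also that numbers of modulus at most $3\gamma$ are given on the edges of the cells, vanishing on $\pa G$ and compatible with \eqref{q1} by Stokes' theorem. Then there is a standard $m$ with these edge integrals, and with derivatives bounded in terms of $L$. Indeed, split $\curl u_*$ by a partition of unity at scale $L$, and use $J\cB$ to move each piece to a bump in its cell. Correct the edge integrals by fields supported in strips of unit width which join adjacent cells. Cancel the checkerboard in dominoes, and join the boundedly many remaining charges of each cell by strips. Each operation costs $O(\gamma)$.

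To obtain an initial state, choose edge numbers whose sums around the cells are the integrals of $\curl u_*$. They can be taken to vanish on $\pa G$, except on one edge in each component of $G$. Round all the other numbers to multiples of $2\gamma$. The new sums determine the total charges of the cells, a host taking the remainder next to each exceptional edge. The rounding errors are the edge integrals of $m$.

\emph{The source.} Let $\chi$ be a cut-off which passes from $1$ to $0$ in the middle of $G\setminus G^-$. On $G^+\setminus G^-$ we have $\curl f=D_u\omega=0$. Hence $g=\curl((1-\chi)f_*)$ is tiny and, near $G$, is supported in $\supp\na\chi$. Split $g=\sum_Qg_Q$ by a partition of unity adapted to the cells.

In each cell near $\supp\na\chi$, let the two hosts gain charge at the rates $\int g_Q+\delta'$ and $-\delta'$, where the tiny constant $\delta'$ exceeds $|\int g_Q|$. Once the first host has passed $\gamma$, its role is handed over smoothly, in the next unit time interval, to a negative particle of the cell. The second host is treated symmetrically. All charges thus remain in their stated ranges.

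Applying $J\cB$ cell by cell, we add to $(1-\chi)f_*$ a tiny field supported in $G$, and obtain $F_0$ with $\curl F_0=\sum\dot\gamma_i\rho_i$. We \emph{define} $m$ by the evolution \eqref{q2}. Taking the curl shows that \eqref{q1} is preserved, whatever the motion of the particles.

\emph{A unit time step.} Start from a standard state. Use Lagrangian coordinates of $u_*$ normalized at the final time, and perform three successive motions.

First return the particles to the sites. The areas of intersection of the transported unit squares with the final ones form a doubly stochastic matrix, whose support contains a permutation. The required displacements are therefore bounded, and they vanish in cells with hosts. Move each particle to a free position near its target, and then to the target. Do this in boundedly many rounds, with particles far apart in each round, along paths which avoid the other particles. The separation and the speeds do not depend on $L$.

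Now each cell contains $L^2/2+O(L)$ particles of either sign. By \eqref{q2}, the edge integrals of $m$ which would result at the final time are $O(\gamma L)$. The constants in both statements are independent of $L$. Exchanging two particles of opposite sign across an interior edge changes its integral by $\pm2\gamma+O(1)$. For large $L$ there are enough particles to reduce every edge integral below $3\gamma$ by $O(L)$ exchanges per edge. This is the second motion. The tiny contribution of the hosts can be ignored in choosing it.

By Stokes' theorem, the total charge of a cell is now at most $14\gamma$ in modulus. The third motion is a permutation within each cell which restores the checkerboard. The last two motions are performed in rounds, along lines between the sites, so the separation is again independent of $L$.

The final $m$ differs from the standard field with the same edge integrals by $\na\Phi_0$, where $\Phi_0$ vanishes at all vertices and near $\pa G$. In particular, $\Phi_0$ is bounded in terms of $L$. We remove this difference by taking for $\pi_1$ the transported function $\Phi_0$, multiplied by a temporal bump of integral one. The state is standard again, and all bounds are uniform in time.
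\end{proof}

\subsection{An irrotational ambient flow}
Choose a tame partition of unity $\chi_i$ near $G$, with $\chi_i=1$ on the disc of radius $20c$ about $X_i$ and with supports of bounded diameter. Extend it to $G^{++}$ by composing with a smoothed Lipschitz retraction onto $G$. Then $|x-X_i|\lesssim1+\dist(x,G)$ and $|x-X_i|\le B/2$ on $\supp\chi_i$. Two supports meet only if $|X_i-X_j|\lesssim1$.

Identify vectors with complex numbers. For a complex function $\cH$, put $w=\na^\perp\Im\cH$ and $g=2\pa_{\bar z}\cH=w+\na\Re\cH$. For any $(U,P)$, a direct computation gives
\begin{equation}\label{lamb}
\E\big(U+w,\ P+D_U\Re\cH-|w|^2/2\big)=\E(U,P)+\cL_Ug+\curl(U+g)\,Jw .
\end{equation}
Whenever a function below has a pole at $X_i$, its principal part is multiplied by a radial cut-off which vanishes for $|z-X_i|\le c$ and equals $1$ for $|z-X_i|\ge2c$. We call $\{|z-X_i|\le2c\}$ the $i$-th disc.

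Take the function $(2\pi z)^{-1}*(\chi_im)$ and subtract the first $N$ terms of its expansion at infinity in powers of $(z-X_i)^{-1}$. The difference is $O(|z-X_i|^{-N-1})$, and we cut it off at distance comparable to, and less than, $B/30$. Let $\cH$ be the sum over $i$. Outside the discs, $2\pa_{\bar z}\cH-m$ is tiny.

Put $v_0=u_*+\na^\perp\Im\cH$, and give it the pressure from \eqref{lamb} with $P=p_*+\pi_1$. In $G^+\setminus G$ we pass from $p_*$ back to $p$, at a tiny cost by (H3). By lemma \ref{quant} and \eqref{lamb}, the force $f_0=\E(v_0,p_0)-f_{\rm ext}$ is tiny outside the discs and tame inside them. By \eqref{moll},
\[
w:=v_0-u=\na^\perp\psi,\qquad p_0=p+\pi,\qquad\|(\psi,w)\|_N+\|\pi\|_{N-1}\lesssim1 .
\]
These three fields are supported in $G^+$, and their norms decay like $(1+\dist(\cdot,G))^{C-N}$.

\subsection{Loads}
For a velocity $v$ with force $f_v$, the \emph{load} on the $i$-th particle is
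\[
(F_i,Q_i,W_i)=\int\chi_i\big(f_v,\ (x-X_i)\times f_v,\ f_v\cdot(v-\dot X_i)\big)\,dx .
\]
A family of loads is \emph{null} if it equals $(0,\dot s_i,\dot e_i)$, where $s_i,e_i$ are bounded together with $N$ derivatives. The \emph{transfer} from $j$ to $i$ with value $(F,Q,W)$ is the family which equals $(F,Q,W)$ at $i$, equals
\[
-\big(F,\ Q+(X_i-X_j)\times F,\ W+(\dot X_i-\dot X_j)\cdot F\big)
\]
at $j$, and vanishes elsewhere. Its total force, torque and power in a fixed frame are zero.

\begin{lem}\label{loads}
The loads of $v_0$ are the sum of a null family and of transfers between particles at bounded distance. The values of the transfers are bounded with $N-1$ derivatives.
\end{lem}

\begin{proof}
We have $f_0=f+\div\Pi$, where
\[
\Pi=(D_u\psi)J+2\psi\,\na u\,J+w\otimes w+\pi\I .
\]
The matrix $\na u\,J$ is symmetric and orthogonal to $\na u$. Hence
\[
\Pi_{21}-\Pi_{12}=2D_u\psi,\qquad\Pi:\na u=\omega D_u\psi+w\cdot\na u\,w .
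\]
On $\supp\psi$ we also have $f\cdot w=-\div(\psi Jf)-\psi D_u\omega$. Together with \eqref{balanced}, these identities give, for $R_0=R+\Pi$,
\begin{align*}
f_0&=\div R_0,\\
x\times f_0&=-D_u(s+2\psi)+\div(R_0^TJx-\mu),\\
f_0\cdot v_0&=D_u\big(\tfrac12|w|^2-\psi\omega-e\big)+\div\big(R_0^Tu-\varphi+(\tfrac12|w|^2+\pi)w-\psi Jf\big).
\end{align*}
For any density $a$ and current $b$ supported in $G^{++}$,
\[
\int\chi_i(D_ua+\div b)=\frac d{dt}\int\chi_ia+\sum_j\int a(\chi_iD_u\chi_j-\chi_jD_u\chi_i)+b\cdot(\chi_i\na\chi_j-\chi_j\na\chi_i).
\]
The summands are antisymmetric in $i,j$, so they define transfers. In the value of such a transfer, $x$ and $u$ appear only through $x-X_i$ and $u-\dot X_i$. The bounds follow from the decay away from $G$.
\end{proof}

\subsection{Cancellation of the loads}

\begin{prop}\label{gas}
For large $B$ and $t\ge t_0+1$ there is a pair $(v,p_v)$, equal to $(u,p)$ outside $G^+$, with the following properties. The field $v$ is smooth and tame of order $N$. The force $f_v=\E(v,p_v)-f_{\rm ext}$ is tiny outside the discs, and its loads are null. For $2c\le|z-X_i|\le16c$, the complex conjugate of $v-\dot X_i$ is, up to a tiny error, a tame meromorphic function on $|z-X_i|<20c$ whose only pole is at $X_i$ and has order at most $N+2$.
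\end{prop}

\begin{proof}
We choose a large $d$, then a small $\tau$, and then $B$. Let $\beta_n(t)$ be a partition of unity at scale $\tau$, with $\beta_n$ supported in $|t-n\tau|<\tau$ and equal to $1$ on $|t-n\tau|\le\tau/3$. We use only the windows contained in $(t_0,\infty)$.

A \emph{link} $e=(i,j,n)$ is a pair of particles, in an arbitrarily chosen order, whose distance at time $n\tau$ is below a large fixed constant. By the assumption on the vertices of $G$, particles at distance $D\le B/2$ are joined by a path of $O(D)$ links.

Colour the links of each window with $O(d^2)$ colours, so that links of one colour are $d$ apart. Give the colours disjoint subintervals of $|t-n\tau|\le\tau/3$, of equal length. Let $A_e$ and $A_e'$ be a fixed odd bump and its derivative, both rescaled to the subinterval of $e$ without change of height.

\emph{Controls.} The unknowns are complex functions $a_e(t)$ supported in the $n$-th window, and constants $b_e=(b_{e,1},b_{e,2},b_{e,3})\in\mathbb C\times\R^2$. We use the norms $\sup_e|b_e|$ and $\sup_e\max_{l\le N}\tau^{l-1}\|\pa_t^la_e\|_\infty$. Set
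\[
\cH_e=\frac{a_e}{2\pi}\Big(\frac1{z-X_i}-\sum_{l=0}^{N-1}\frac{(X_i-X_j)^l}{(z-X_j)^{l+1}}\Big)+\frac{A_e}{(z-X_i)^N}+\Xi_e ,
\]
where $\Xi_e$ is the unique combination of $(z-X_j)^{-N}$ and $(z-X_j)^{-N-1}$ with
\begin{equation}\label{Xi}
\pa_z^{N+1}\Xi_e(X_i)=b_{e,1}A_e,\qquad\pa_z^N\Xi_e(X_i)=\mathrm ib_{e,2}A_e+b_{e,3}A_e' .
\end{equation}
The function $\cH_e$ decays like $|z-X_i|^{-N}$, and we cut it off as before. Apply \eqref{lamb} to $(v_0,p_0)$ and $\sum_e\cH_e$. The resulting pair has all the required properties, except possibly that its loads are null.

\emph{The new loads.} The added loads are sums of terms which are linear in one $\cH_e$ or bilinear in two, since the cubic term in the power vanishes. For a compactly supported increment $w'$ of the velocity, the total added force is zero. The total added torque and power are the time derivatives of $\int x\times w'$ and $\int(v_0\cdot w'+|w'|^2/2)$. This holds for each linear or bilinear term separately. Each term is therefore a null family plus transfers from the end $j$ of one of its links to all other particles. The value of each transfer is the load on that particle.

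We treat the linear terms as follows. The integral of $2\pa_{\bar z}\cH_e$ over a disc is $2\pi$ times the residue. After subtracting the transfer $(\dot a_e,0,0)$ along $e$, the forces thus contain time derivatives of $a_e,A_e,A_e'$ only with tiny coefficients. In the torques and powers, we move these derivatives onto the coefficients, at the price of a null family.

Now multiply all transfers, including those of lemma \ref{loads}, by $\beta_n$, and split them along paths of links of the $n$-th window. The sums converge uniformly because of the decay of order $N$. Up to a null family, the loads become the sum of the transfers along the links $e$ with values
\[
(\dot a_e,0,0)+\beta_n(F_e,Q_e,W_e).
\]
It suffices to solve
\begin{equation}\label{control}
\dot a_e=-\beta_nF_e,\qquad\mathcal A_e:=\Big(\frac1\tau\int\beta_nF_e\,dt,\ \frac1\tau\int\beta_nQ_e\,dt,\ \int\beta_nW_e\,dt\Big)=0 .
\end{equation}
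Indeed, a transfer with zero force, whose torque and power have zero integral over a window, is null.

\emph{Solving \eqref{control}.} On a fixed ball of unknowns, the contributions to $\mathcal A_e$ are as follows. The bounds also hold for the Lipschitz constants.
\begin{itemize}
\item Lemma \ref{loads} contributes $O(1)$, independently of the unknowns.
\item The linear terms contribute $O(\tau)$, because $a_e=O(\tau)$ and $A_e,A_e'$ have mean zero. So do the bilinear terms containing some $a_e$. Here we use that, in bilinear terms, time derivatives occur only in the power.
\item The outer cut-offs contribute $O(\tau^{-1}B^{C-N})$.
\item The remaining bilinear terms of two distinct links vanish, unless the links have the same window and colour. They contribute $O(d^{C-N}(1+|b|^2))$.
\item The interaction of $e$ with itself contributes the averages of its load at $X_i$.
\end{itemize}
To compute the last load, let $g$ be $2\pa_{\bar z}$ of the regularized $(z-X_i)^{-N}$. For $\Xi$ holomorphic on the $i$-th disc,
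\[
\int g\cdot\na\Re\Xi=\frac{2\pi}{(N-1)!}\Re\,\pa_z^N\Xi(X_i).
\]
If $\xi$ is a rigid vector field, then $\int(\curl g)\,J\na\Re\Xi\cdot\xi=\pm\int g\cdot\na\Re(\xi\,\pa_z\Xi)$. The pole at $X_i$ exerts no force or torque on itself, and its own power is a multiple of $A_e\dot A_e$ up to bounded terms. By \eqref{lamb} and \eqref{Xi}, the contribution is, up to $O(\tau)$,
\[
\Big(c_1\bar b_{e,1}\,\frac1\tau\int A_e^2,\quad c_2b_{e,2}\,\frac1\tau\int A_e^2,\quad c_3b_{e,3}\int\dot A_eA_e'\Big),\qquad c_1c_2c_3\ne0 .
\]
This is a real-linear map of $b_e$, whose inverse has norm $O(d^2)$.

Use this inverse to write $\mathcal A_e=0$ as a fixed point equation for $b$ in a ball of radius $O(d^2)$. Define the new $a_e$ by integrating $-\beta_nF_e$, after removing its integral with a fixed bump. The equation for $b$ has small Lipschitz constants in both unknowns. The equation for $a$ has a small Lipschitz constant in $a$ and a bounded one in $b$. The map is thus a contraction of a product of balls, in a weighted norm. Its fixed point solves \eqref{control}. It is smooth, because the first equation can be solved for $\dot a$.
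\end{proof}

\section{The filling step}\label{sec:fill}

\subsection{A vortex with prescribed exterior}
Let $(u,p)$ be defined near a circle centred at $0$, with outer normal $\mathbf n$. Let $L(t)$ and $E(t)$ be given functions. Their \emph{defect} is
\[
\Big(\frac d{dt}\oint x\,u\cdot\mathbf n+\oint(u\,u\cdot\mathbf n+p\mathbf n),\quad\dot L+\oint(x\times u)\,u\cdot\mathbf n,\quad\dot E+\oint(\tfrac12|u|^2+p)\,u\cdot\mathbf n\Big).
\]
If $u$ fills the disc and has angular momentum $L$ and energy $E$, then the defect equals
\begin{equation}\label{defect}
\int(f,\ x\times f,\ f\cdot u),\qquad f=\E(u,p).
\end{equation}
We call $(u,L,E)$ \emph{$\epsilon$-consistent} if, for some pressure, both the defect and $\E(u,p)$ near the circle are at most $\epsilon$.

\begin{lem}\label{vortex}
There is an absolute constant $C_0$ with the following property. Fix $n$ and $N_1$, and let $K$ be large. Let $W=1/(\mathrm iz)+W_1$, where $W_1(\cdot,t)$ is the sum of a holomorphic function on $|z|<3K$ and a polynomial in $1/z$ of degree at most $n$ with imaginary residue. Assume that on a half-line in time
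\[
|\pa_t^j(W_1,L,E)|\lesssim_jK^{-C_0(j+1)}\qquad(1\le|z|\le2K,\ j\ge0),
\]
and that $(\overline W,L,E)$ is $\epsilon$-consistent on $|z|=K$, with $\epsilon\le1$. Then there is a smooth $(u,p)$ on $|z|\le K$ such that $u=\overline W$ near the boundary and
\[
|\E(u,p)|\lesssim K^{-N_1}+K^C\epsilon,\qquad|D_u^j\na u|+|D_u^j\E(u,p)|\lesssim_jK^{C(j+1)}.
\]
Its angular momentum and energy differ from $L$ and $E$ by constants plus $O(K^{-N_1})$.
\end{lem}

It is essential that $C_0$ and $C$ do not depend on $n$ or $N_1$. The lemma is proved in section \ref{sec:orr}. By scaling and reflection, it applies to vortices of any size and either sign.

\subsection{Construction of the clusters}
For large $K$, set
\[
n=N(N+5),\qquad r=K^{-(4n+10)C_0},\qquad\rho=rK^{-2C_0},\qquad M=r^{-N-5},\qquad\nu=\frac{(n+1)M}{4\pi r^2},
\]
and choose $B\sim M$. Then $r^n=M^{-N}$. Work in the frame of one particle $X_i$, absorb its acceleration in the pressure, and take $8c$ as the unit of length.

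By proposition \ref{gas}, $\bar v$ equals a meromorphic function $V$ on $1/4\le|z|\le2$, up to a tiny error. With $(0,\dot s_i,\dot e_i)$ the load, put
\[
L=\int_{|z|<1}x\times v-s_i,\qquad E=\int_{|z|<1}\tfrac12|v|^2-e_i .
\]
The force in the rest of $\supp\chi_i$ is tiny. By \eqref{defect}, $(v,L,E)$ is therefore $O(M^{C-N})$-consistent on the unit circle.

Mollify $V,L,E$ in time at the scale $1/\nu$, with a kernel having $N$ vanishing moments. This changes the $j$-th derivative, $j\le N$, by $O(\nu^{j-N})$. Call the results $\tilde V,\tilde L,\tilde E$.

Let $z_l=re^{\mathrm i(\nu t+2\pi l/n)}$ for $1\le l\le n$, and let
\[
W_0=\frac M{2\pi\mathrm i}\Big(\frac nz-\sum_l\frac1{z-z_l}\Big)=-\frac{M}{2\pi\mathrm i}\,\frac{nz_1^n}{z(z^n-z_1^n)} .
\]
The regular part of $W_0$ at $z_l$ is $(n+1)M/(4\pi\mathrm iz_l)=\overline{\dot z_l}$. Thus $W_0$ describes a rotating system of point vortices. Define
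\[
W=W_0+\tilde V+\sum_{k=n+1}^{2n}c_k(t)\,(r/z)^k,
\]
where the $c_k$ are chosen so that $W-W_0$ vanishes at every $z_l$. This is a discrete Fourier inversion, and $|c_k|\lesssim r^{-N-2}$. On $1/2\le|z|\le2$ we have $W-\tilde V=O(M^{1-N})$. Hence $(\overline W,\tilde L,\tilde E)$ is still $O(M^{C-N})$-consistent. On $\rho\le|z|\le1$,
\begin{equation}\label{small}
|\pa_t^j(W-W_0)|\lesssim_j\nu^jr^{-N-2}K^{4nC_0}=\nu^jM\rho^2K^{-6C_0}.
\end{equation}
Away from its poles, $\overline W$ solves the Euler equations with Bernoulli's pressure. The only error is a multiple of $\na\arg z$ of size $O(M^{C-N})$ for $|z|\ge\rho$, caused by $\dot\gamma_i$.

We apply lemma \ref{vortex} in the disc of radius $K\rho$ about each pole, with unit of length $\rho$. In the corresponding unit of time, $\nu$ becomes $O(K^{-4C_0})$. The relative size of the other poles' field is $O(K^{1-2C_0})$. Together with \eqref{small}, this gives the bounds on $W_1$. It remains to choose the two functions of time.

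At $z_l$, use the frame of $z_l$. Take the actual angular momentum, and the energy with that of the point vortex subtracted under the integral. The regular part of the velocity vanishes at the centre, so the fluxes through shrinking circles tend to zero. Hence the defect vanishes.

At the origin, subtract from $\tilde L,\tilde E$ the angular momentum and energy of $\overline W$ in $K\rho<|z|<1$. The energy is renormalized by excising small discs about the $z_l$ and subtracting the constant logarithmic divergence. The conservation laws in this region show that the resulting triple is $O(M^{C-N})$-consistent.

For $W_0$ and $\tilde L=\tilde E=0$, all these functions are constant, since the configuration rotates rigidly. We subtract those constants. The units of angular momentum and energy are comparable to $M\rho^2$ and $M^2$, so \eqref{small} gives the required bounds on what remains.

Choose $N_1$ so that $K^{-N_1}\le M^{-N}$, and fill the $n+1$ small discs by lemma \ref{vortex}. In $1/2<|z|<1$, pass from $\overline W$ to $v$ by cutting off the stream function of the difference. Outside the unit discs keep $v$. This defines $u'$. On each overlap the two pressures have almost the same gradient, so we join them by a cut-off as well.

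\subsection{Conclusion}
By construction $f'=\E(u',p')-f_{\rm ext}=O(M^{C-N})$. For the terms built from mollified data, the $j$-th material derivative is $O(M^{C(j+1)})$ for every $j$. The Landau--Kolmogorov inequality along trajectories then bounds it by $M^{C(j+1)-N/2}$. The remaining terms are tiny, or are mollification errors. Hence, for $S=M^{C'}$ with a large absolute $C'$,
\[
|u'-u|\le S,\qquad\|\na u'\|_{N,S}\le S,\qquad\|f'\|_{N-1,S}\lesssim M^{C-N/2}.
\]

The pair $(u',p')$ agrees with $(v,p_v)$ near each unit circle. Inside, its angular momentum and energy are $L+s_i'$ and $E+e_i'$, up to constants. By the same interpolation, $s_i'$ and $e_i'$ are $O(M^{C-N/2})$ in the norm $\|\cdot\|_{N,S}$. By \eqref{defect}, the loads of $u'$ are \emph{exactly} $(0,\dot s_i',\dot e_i')$.

Let $\cB_i$ be the Bogovskii operator of the disc of radius $B$ about $X_i$. Define
\begin{gather*}
R^i=\cB_i(\chi_if'),\qquad s^i=-s_i'\rho_i,\qquad e^i=-e_i'\rho_i,\\
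\mu^i=\cB_i(R^i_{21}-R^i_{12}-D_{u'}s^i),\qquad\varphi^i=\cB_i(R^i:\na u'-D_{u'}e^i).
\end{gather*}
The values of the three loads say precisely that the three arguments of $\cB_i$ have mean zero. Summing over $i$ gives \eqref{balanced}. By appendix \ref{app:kernel}, $[f']_S\lesssim M^{C-N/2}$. All exponents $C,C'$ are absolute, so this is at most $S^{-N_0}$ once $N$ is large in terms of $N_0$, and $K$ is large. This proves proposition \ref{prop}, given lemma \ref{vortex}.

\section{The Orr step}\label{sec:orr}

The notation of this section is independent of that of section \ref{sec:gas}. We use appendix \ref{app:formal} throughout. In particular, for a profile, $O(q)$ means that all its derivatives are bounded by constants times $q$, and $o(q)$ means $O(K^{-c}q)$ for some fixed $c>0$. All such terms are regular functions of the unknowns and the data.

\subsection{The reference vortex}
Let $(r,\vartheta)$ be polar coordinates, and put $x=K\vartheta$, $y=K(r^2-1)/2$. After dilating space and time by $K$, the area element is $dx\,dy$. The vorticity equation becomes
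\[
\pa_t\omega+\{\psi,\omega\}=0,\qquad\{\psi,\omega\}=\psi_y\omega_x-\psi_x\omega_y,\qquad\omega=\Delta\psi=\pa_y(r^2\psi_y)+r^{-2}\psi_{xx},
\]
with $r^2=1+2y/K$. The indices $1,2$ will denote angular and radial components.

The reference flow $\psi_0(y)$ has angular velocity $U=\psi_0'$, where
\[
U=1\quad(y\le0),\qquad U=1/y\quad(1\le y\le2),\qquad U=r^{-2}\quad(y\ge3).
\]
On $[0,3]$ we take $U\ge1/3$, with bounded derivatives. Thus the core rotates rigidly, the exterior is the flow $1/(\mathrm iz)$ of lemma \ref{vortex}, and in the layer $1<y<2$ a revolution lasts about $K$ shear times.

With a large absolute constant $C_1$, set
\[
\la=K^{C_1},\qquad\eta=K^{-1/10},\qquad\sigma=\eta^3\la^{-3},\qquad\varepsilon=\la^{-3/2},\qquad T=\varepsilon t .
\]
In the bounds of the form $\la^{-a}K^C$ below, $C$ does not depend on $C_1$.

\subsection{A cascade of waves}
Fix a large integer $m$ and a small $c_0>0$. Let $\chi_0,\dots,\chi_m$ be cut-offs in $(T,y)$ with bounded derivatives. They are supported in the layer, and each is supported where the next equals $1$.

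\begin{lem}\label{cascade}
Let $\bar\psi(T,x,y)=\psi_0+O(K^{-10})$, with velocity $\bar u$. Let $a(T)=O(1)$, and let $b(T,y)=O(1)$ be supported where $\chi_0=1$. There are a velocity $w$ and a symmetric tensor $R(T,x,y)$, supported in $\{|x|\le c_0K\}\cap\supp\chi_m$, with the following properties.
\begin{enumerate}[(i)]
\item The function $\curl\big(\E(\bar u+w,0)-\E(\bar u,0)-\div R\big)$ is the curl of a compactly supported field of size $\lesssim K^{C-m}$. This function and $\na w$ are bounded, together with all their derivatives along $\bar u+w$. The integrals of $w$ and of $w\otimes w-R$ against functions of class $O(1)$ are $\lesssim K^{-m}$.
\item $\la^2R$ is a regular function of $(K^{10}(\bar\psi-\psi_0),a,b)$.
\item If $\bar\psi=\psi_0$, then $\int R_{12}\,dx=O(\sigma)$ and
\begin{equation}\label{zonal}
\int\curl\div R\,dx=\tfrac{3\pi}{16}\,\sigma(1+a)^3\,\pa_y^2\big(y^2\pa_y(y^{-2}b)\big)+o(\sigma).
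\end{equation}
If also $b=0$, then
\begin{equation}\label{moment}
\int xR_{12}\,dx=-\tfrac\pi4\eta^2\la^{-2}\big((1+a)^2\chi_0^2+o(1)\big).
\end{equation}
In that case the $x$-integrals of $R_{11}-R_{22}$, $K^{-1}x\,\Xi R$ and $K^{-1}x^2\,\Xi R_{12}$ are $o(\eta^2\la^{-2})$ whenever $\Xi=O(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{The ansatz.} The waves are indexed by the nodes $\nu$ of a binary tree of depth $m$. A node of depth $j$ has the window $|x-x_\nu|\le L_j=8^{-j}c_0K$. The root is at $0$, and the children of $\nu$ are at $x_\nu\pm L_j/2$. The \emph{centre} $|x-x_\nu|\le L_j/4$ meets no window of a descendant. Put
\[
s=s_\nu=(1+|x-x_\nu|^2)^{1/2},\qquad\eta_j=\eta^{9^{-j}},\qquad\la_{-1}=1,\quad\la_0=\la,\quad\la_j=\eta_j^{-2}K\la_{j-1}\ \ (j\ge1).
\]
A \emph{profile} is a function of $(T,x,y)$ and of the $2\pi$-periodic phases of the nodes whose windows contain $x$. The phases are evaluated at
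\[
\theta_\nu=\la_j\Big(t-(x-x_\nu)y+\sum_{i=-1}^{j-1}\phi_{\nu,i}\Big),
\]
where $\phi_{\nu,i}$ involves only the phases of ancestors of depth at most $i$. Physical derivatives act on profiles by the chain rule, and $\pa_x^\circ$ denotes the derivative at fixed phases. Averaging over the deepest phase commutes with physical derivatives.

The wave $\nu$ has stream function $\psi_\nu$, velocity $w_\nu$ and vorticity $\zeta_\nu$. These depend on the phases of $\nu$ and its ancestors, and have mean zero in $\theta=\theta_\nu$. Let
\[
f_\nu=\chi_j\sin\theta-b_\nu\cos2\theta .
\]
For the root, take $b_\nu=b$ and multiply $f_\nu$ by $1+a$. Otherwise $b_\nu=O(1)$ is an unknown function of $T,y$ and the phases of the ancestors. We look for
\begin{equation}\label{ansatz}
\begin{aligned}
\zeta_\nu&=\eta_j\pa_\theta f_\nu+O(\eta_j^{9/4})+z_\nu,\qquad z_\nu=O(\eta_j^{1/2}),\quad z_\nu=0\text{ on the centre},\\
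\psi_\nu&=|\na\theta_\nu|^{-2}\pa_\theta^{-2}\zeta_\nu+O(\eta_j^{9/4}\la_j^{-2}s^{-2}),\\
\phi_{\nu,i}&=O\big(\eta_i^{2/5}s/(K\la_i)\big).
\end{aligned}
\end{equation}
The unknowns are the $b_\nu$ and the four $O$-terms, each divided by its displayed size.

In the window of $\nu$, every ancestor has weight $s\sim K$. Induction on the depth gives
\begin{equation}\label{grad}
(\pa_x,\pa_y)\theta_\nu=-\la_j\big(y+O(\eta_j^3),\ x-x_\nu+O(\eta_j^3s)\big).
\end{equation}
At fixed $\theta_\nu$, the derivative $\pa_x$ costs $\la_{j-1}$, and $\pa_y$ costs $K\la_{j-1}\le\eta_j^2\la_j$. Hence
\begin{equation}\label{vel}
\pa_y\psi_\nu=O\big(\eta_j^{1/2}\la_j^{-1}s^{-1}\big),\qquad\pa_x\psi_\nu=O\big(\eta_j^{1/2}\la_j^{-1}s^{-2}\big).
\end{equation}
On the centre, writing $\xi=x-x_\nu$,
\begin{equation}\label{lead}
w_\nu=-\frac{\eta_j}{\la_j}\,f_\nu\,\frac{(\xi,-y)}{\xi^2+y^2}+\frac{\eta_j^{9/4}}{\la_j}\big(O(s^{-1}),O(s^{-2})\big).
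\end{equation}

\emph{The phases.} In the window of $\nu$, write $\psi_{(i)}$ for the stream function of its ancestor of depth $i$, and $\psi_{(-1)}=\bar\psi-\psi_0$. Let $D_i$ be the material derivative of $\psi_0+\sum_{l\le i}\psi_{(l)}$. We require that $D_i$ annihilate the partial sum of $\theta_\nu$ which ends with $\phi_{\nu,i}$. This amounts to
\begin{equation}\label{phase}
D_i\phi_{\nu,i}=\Big\{\psi_{(i)},\ (x-x_\nu)y-\sum_{l<i}\phi_{\nu,l}\Big\},\qquad\phi_{\nu,i}\big|_{x=x_\nu}=0 .
\end{equation}
By these equations, the phase of an ancestor is moved only by that ancestor and by deeper waves. By \eqref{grad} and \eqref{vel}, each ancestor of $\nu$ moves it at a rate $O(K^{-2})$. After this substitution, $D_i$ acts on profiles as $U\pa_x^\circ$, plus a vector field with coefficients $O(K^{-2})$. The same holds for $D_{j-1}$ on profiles containing $\theta_\nu$.

The right side of \eqref{phase} is $O(\eta_i^{1/2}/(K\la_i))$. Integrating in $x$ thus reproduces the bound in \eqref{ansatz}, with the gain $\eta_i^{1/10}$.

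\emph{The amplitudes.} We require $\Delta\psi_\nu=\zeta_\nu$. Since $\Delta\psi_\nu-|\na\theta_\nu|^2\pa_\theta^2\psi_\nu=O(\eta_j^{5/2})$, this determines the remainder in $\psi_\nu$, again with a gain.

For a node $\kappa$ of depth $l$, multiply $\psi_\kappa$ by a cut-off which is supported in its window and equals $1$ on $|x-x_\kappa|\le3L_l/4$. Let $R_\kappa$ be the $\theta_\kappa$-average of the tensor square of the resulting velocity. Let $\Pi_\nu$ average over the phases of the descendants of $\nu$, and then remove the mean in $\theta_\nu$. The component of the vorticity equation belonging to $\nu$ is
\[
D_{j-1}\zeta_\nu+\{\psi_\nu,Z\}+\Pi_\nu\{\psi_\nu,\zeta_\nu\}+\sum_{\kappa\text{ below }\nu}\Pi_\nu\curl\div R_\kappa=0,
\]
where $Z$ is the vorticity of $\bar\psi$ and of the ancestors. In both brackets at least one derivative is taken at fixed $\theta_\nu$. The equation therefore reads
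\begin{equation}\label{amp}
U\pa_x^\circ\zeta_\nu=-\sum_\kappa\Pi_\nu\curl\div R_\kappa+O\big(\eta_j^{5/2}(s^{-2}+K^{-1})\big).
\end{equation}
We integrate it from $x_\nu$, with the datum $\eta_j\pa_\theta f_\nu$. The last term gives $O(\eta_j^{5/2})$, and the sum defines $z_\nu$.

After $\Pi_\nu$, a derivative costs at most $K\la_j$. A child therefore contributes $O(\eta_{j+1}^6s_\kappa^{-2}+K^{-2})$ to the sum, and a deeper node contributes $O(K^{-2}s_\kappa^{-2})$. Hence $z_\nu=O(\eta_j^{2/3})$. Both bounds improve on \eqref{ansatz}.

\emph{Creation and removal.} If $j<m$, we require that $\zeta_\nu$ vanish at $x_\nu\pm3L_j/4$. The condition on each side will determine $b_\kappa$ for the child $\kappa$ on that side.

We use the following identity. Let $\tilde u$ be a background flow with material derivative $\tilde D$, and let $w=\na^\perp\psi$ have zero average $\langle w\rangle$ over phases on which $\tilde u$ does not depend. Put $R=\langle w\otimes w\rangle$ and $F=\tilde Dw+w\cdot\na\tilde u+w\cdot\na w-\div R$. Averaging $F\cdot w$ gives
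\begin{equation}\label{energy}
\tfrac12\tilde D\operatorname{tr}R+R:\na\tilde u+\div\varphi=-\langle\psi\curl F\rangle,\qquad\varphi=\big\langle\tfrac12|w|^2w+\psi JF\big\rangle .
\end{equation}

Apply this on the centre of $\kappa$, where the equations for $\kappa$ say that $\curl F=0$. Abbreviate $\eta'=\eta_{j+1}$ and $\la'=\la_{j+1}$. By \eqref{lead}, $F$ is $\eta'f_\kappa/\la'$ times a bounded vector independent of $\theta_\kappa$, plus $O(\eta'^{9/4}/\la')$. The leading part of $\psi_\kappa$ is a multiple of $\pa_\theta^{-1}f_\kappa$, which is orthogonal to $f_\kappa$. Moreover $\langle f_\kappa^3\rangle=\frac34b_\kappa$, since $b_\kappa$ will be supported where $\chi_{j+1}=1$. It follows that
\begin{equation}\label{flux}
\varphi_2=\frac{\eta'^3}{\la'^3}\Big(\frac{3\,b_\kappa\,y}{8(\xi^2+y^2)^2}+o(s_\kappa^{-2})\Big),\qquad\int\varphi_2\,dx=\frac{\eta'^3}{\la'^3}\Big(\frac{3\pi b_\kappa}{16y^2}+o(1)\Big).
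\end{equation}
Furthermore,
\[
R_\kappa:\na\tilde u=U'(R_\kappa)_{12}+O\big(\eta_j^{1/2}\eta'^2\la'^{-2}s_\kappa^{-2}\big),\qquad\eta_j^{1/2}=\eta'^{9/2}.
\]
On averaged profiles, $\pa_x$ costs only $\la_j$. By \eqref{grad}, $\pa_y$ equals
\[
\mathsf d:=-\la_j(x_\kappa-x_\nu)\,\pa_{\theta_\nu},
\]
up to a relative error $O(s_\kappa/K+\eta_j^3)$.

Integrate \eqref{energy} over the centre. Its first term contributes $O(K^{-1}\la'^{-2})$. Since $K\la_j=\eta'^2\la'$ and $U'=-y^{-2}$, we obtain
\[
\int(R_\kappa)_{12}\,dx=y^2\,\mathsf d\int\varphi_2\,dx+o(\eta'^5\la'^{-2}).
\]
Likewise, $\int\curl\div R_\kappa\,dx=\mathsf d^2\int(R_\kappa)_{12}\,dx+O(K^{-1}\log K+\eta_j^3)$. The rest of the window of $\kappa$, and the deeper nodes, contribute $O(K^{-1})$. As $\eta'^9=\eta_j$, the boundary condition becomes
\begin{equation}\label{bc}
c_\kappa\,\pa_{\theta_\nu}^3b_\kappa=U\pa_{\theta_\nu}f_\nu+o(1),
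\end{equation}
where the constant $c_\kappa\neq0$ does not depend on $K$. Both sides have mean zero in $\theta_\nu$, and we solve for the mean-zero $b_\kappa$.

We use \eqref{bc} in place of the boundary condition. The two differ by derivatives of the errors in the other equations, with polynomially bounded coefficients.

\emph{Solving the system.} Order the $b_\nu$ by depth. The system then has the form required in lemma \ref{formal}, and can be solved up to any power of $K^{-1}$. The iteration is local in $(T,y)$. It preserves the property that nothing depends on $\theta_\nu$ outside $\supp\chi_j$. This justifies the support of $b_\kappa$ used above.

For $|x-x_\nu|\ge3L_j/4$ there are no descendants. There, the equations for $(\zeta_\nu,\psi_\nu)$ are homogeneous, with small coefficients. If $j<m$, the datum is negligible, so these profiles are negligible too.

Let $w$ be the velocity of the sum of the cut-off stream functions, and let $R=\langle w\otimes w\rangle$, averaged over all phases. This gives (ii). The only error which is not negligible comes from cutting off the leaves. It is a bounded profile with mean zero in the phase of the leaf.

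A profile $P$ with mean zero in its deepest phase $\theta_\nu$ equals $\div(\na\theta_\nu|\na\theta_\nu|^{-2}\pa_\theta^{-1}P)$, plus a profile of the same kind which is smaller by $\eta_j^2$. Iterating this, and using $\la_m\ge K^m$, we get the smallness assertions in (i). Each phase changes at a bounded rate along $\bar u+w$, by \eqref{grad}, \eqref{vel} and \eqref{phase}. This gives the bounds on the material derivatives.

\emph{Proof of (iii).} Apply \eqref{energy} to the whole of $w$, with background $\psi_0$. Its right side is negligible for large $m$. On the centre of the root, \eqref{flux} holds with the factor $(1+a)^3$. Elsewhere $w,F=O((\la K)^{-1})$ and $\psi=O((\la K)^{-2})$, so this region contributes $o(\sigma)$ to $\int\varphi_2\,dx$. The time derivative contributes $O(\varepsilon\la^{-2}K)=o(\sigma)$. Now
\[
R:\na\bar u=r^2U'R_{12},\qquad\int\curl\div R\,dx=\pa_y^2\Big(r^2\int R_{12}\,dx\Big),
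\]
and the first two claims follow.

For the others, use \eqref{lead} on the centre, together with
\[
\int_\R\frac{x^2y}{(x^2+y^2)^2}\,dx=\frac\pi2,\qquad\int_\R\frac{x^2-y^2}{(x^2+y^2)^2}\,dx=0 .
\]
Outside the centre, \eqref{vel} gives $\la^2R=O(K^{-2})$ and $\la^2R_{12}=O(K^{-3}+K^{-2}\sum_\kappa s_\kappa^{-2})$. These bounds suffice.
\end{proof}

\subsection{Proof of lemma \ref{vortex}}
Take $C_0=4C_1$. We may increase $n$, and we take $n$ and $m$ large in terms of $N_1$.

\emph{Placement of the cascades.} We use families $i=0,\dots,i_*$. Each consists of $2n+1$ equally spaced copies of lemma \ref{cascade}, and all sectors are disjoint. The errors at the edge of one family will be removed by the next. Accordingly, the cut-off $\chi_0$ of family $i+1$ equals $1$ on a $y$-interval containing a neighbourhood of the supports of family $i$.

Family $0$ is always active. It has $b=0$ and individual amplitudes $a_l(T)$. For $i\ge1$, family $i$ has $a=0$ and a common function $b=b_i$. It is active only within distance $1$ of the times $T\in P^i\mathbb Z$, and its temporal cut-offs equal $1$ within distance $1/2$. Here $P=\lfloor K^{c/2}\rfloor$, where $c>0$ is small enough that the terms $o(\sigma)$ below are $O(K^{-c}\sigma)$. We fix $i_*$ so that $P^{i_*}\ge K^m$. Let $R$ be the sum of all the stresses.

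\emph{The mean flow.} Let $\omega_0=\Delta\psi_0$. We deform the circles to $y=I+g(T,x,I)$ for $-1\le I\le4$, where $g$ has mean zero in $x$. Define $\bar\omega$ to be constant inside this annulus, zero outside it, and
\[
\bar\omega(T,x,I+g)=\omega_0(I)+\frac{q(T,x,I)}{1+g_I},\qquad\supp q\subset\{1<I<2\}.
\]
Let $\bar\psi$ be the sum of three terms: the logarithmic potential of $\bar\omega$, the stream function of the holomorphic part of $W$, and the stream function of an auxiliary uniform velocity $\mathbf c(T)$.

Fix bumps $\varsigma_0,\varsigma_1,\varsigma_2$ which are dual to $1,I,\log I$ and supported where $\chi_0=1$ for family $0$. We solve
\begin{align}
\varepsilon\pa_Tg+\pa_x\big[\bar\psi(T,x,I+g)\big]&=0,\label{m1}\\
\varepsilon\pa_Tq+\pa_x(\bar\psi_yq)+(1+g_I)\curl\div R&=\textstyle\sum_{l=0}^2\mu_l(T)\varsigma_l(I),\label{m2}
\end{align}
where $\bar\psi_y$ and $\curl\div R$ are evaluated at $y=I+g$, and the multipliers $\mu_l$ are free. Equation \eqref{m1} says that the curves are material. Equation \eqref{m2} is then the mean vorticity equation. We impose two further conditions:
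\begin{enumerate}[(a)]
\item The circulation and the multipoles of orders $1,\dots,n$ of $\bar\omega$ are those of $W$.
\item On the disc of the lemma, the angular momentum of $\bar u-\mathbf c$, and its energy plus $\frac12\int\operatorname{tr}R$, exceed the reference values by $L$ and $E$.
\end{enumerate}
The unknowns are $(g,q,\mathbf c)=O(\la^{-7/5})$, $a_l=O(K^{-1})$ and $b_i=O(1)$. The quadratic terms, the terms $\varepsilon\pa_T(g,q)$, and the data are all $O(\la^{-14/5}K^C)$. By lemma \ref{cascade}(ii), we may evaluate the stress term at $\bar\psi=\psi_0$, $g=0$, with an error $O(\la^{-17/5}K^C)=o(\sigma)$. This error is supported where the cascades are. We now solve for each unknown with a gain, so that lemma \ref{formal} applies.

\emph{Non-zero angular modes.} The principal parts of \eqref{m1} and \eqref{m2} are $\pa_x(Ug+\psi')$ and $U\pa_xq+\curl\div R$, where $\psi'=\bar\psi-\psi_0$. Integrate them in $x$ and use $\Delta\psi'=q-\omega_0'g$ to first order. We are left with the operator $\Delta-\omega_0'/U$.

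In the undilated variables, substitute $\psi'=rUh(r)e^{\mathrm ik\vartheta}$. After multiplication by $r^2U$, the operator becomes
\begin{equation}\label{ode}
(r^3U^2h')'-(k^2-1)rU^2h .
\end{equation}
For $|k|\ge2$ it is coercive, uniformly in $K$. Elliptic regularity in $(x,y)$ then bounds its inverse by $K^C$, with the same $C$ for all derivatives.

For $k=1$ we integrate twice. The homogeneous solution $h=1$ is a pure dipole outside, and it is used to meet (a). The coefficient of the growing solution outside determines $\mathbf c$. Thus $g$, $\mathbf c$ and the non-zero modes of $q$ are $O(\la^{-2}K^C)$.

For $2\le k\le n$, let $h_k$ be the solution of \eqref{ode} which equals $r^{k-1}$ in the core. The layer is thin, so $h_k$ and $r^3U^2h_k'$ change by $O(K^{-1})$ across it. Hence the coefficient of $r^{k+1}$ outside is $(k-1)/k+O(K^{-1})$. In the layer,
\[
h_k,\ h_k'=O(1),\qquad h_k''=2(k-1)Ky+O(1).
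\]
By Green's identity, condition (a) for the mode $k$ prescribes
\[
\int\Theta_k\,\curl\div R,\qquad\Theta_k=rh_ke^{-\mathrm ik\vartheta},
\]
to be a given quantity of size $O(\la^{-14/5}K^C)$.

Integrate by parts twice. In polar components, the Hessian of $\Theta_k$ is $e^{-\mathrm ik\vartheta}$ times a function of $y$. This function is $O(1)$, except for the term $2(k-1)Ky$, which is paired with $R_{12}$. The trace of $R$ does not appear. Expand $e^{-\mathrm ikx/K}$ about the angle $\vartheta_l$ of a cascade. By lemma \ref{cascade}(iii), the only leading term comes from \eqref{moment}. Hence the $l$-th cascade of family $0$ contributes
\[
Z_ke^{-\mathrm ik\vartheta_l}\big((1+a_l)^2+o(1)\big),\qquad|Z_k|\ge\la^{-2}K^{-C},
\]
where $o(1)$ is the same regular function of $a_l$ for all $l$.

The other families contribute nothing, by symmetry, and neither do the values at $a_l=0$. The condition thus becomes $\sum_la_le^{-\mathrm ik\vartheta_l}=o(K^{-1})$. Discrete Fourier inversion gives real amplitudes $a_l=o(K^{-1})$.

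\emph{The zero mode.} The mean of \eqref{m1} vanishes identically. Let $\bar q=\int q\,dx$. By \eqref{zonal}, the mean of \eqref{m2} reads
\[
\varepsilon\pa_T\bar q+\sigma\sum_{i\ge1}\mathcal Db_i+\sum_{i\ge0}e_i\in\operatorname{span}(\varsigma_0,\varsigma_1,\varsigma_2),\qquad\mathcal Db=\tfrac{3\pi}{16}\,\pa_I^2\big(I^2\pa_I(I^{-2}b)\big).
\]
Here $e_i=O(K^{-c}\sigma)$ vanishes when family $i$ is inactive, and its support in $I$ is close to that of the family. Using the multipliers, we may assume that $e_i$ is orthogonal to $1,I,\log I$. These are exactly the conditions for inverting $\mathcal D$ on functions supported in an interval.

For $i<i_*$, split $e_i$ by a partition of unity in $T$ at the scale $P^{i+1}$. Family $i$ is active for a time $O(P)$ in each piece, so the piece has time integral $O(PK^{-c}\sigma)=o(\sigma)$. Choose $b_{i+1}=o(1)$, in the corresponding period of activity of family $i+1$, so as to cancel this integral. Then $e_i+\sigma\mathcal Db_{i+1}$ is the $T$-derivative of a function of size $o(\sigma)$.

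For $i=i_*$, spread the integral over each period of activity across an interval of length $P^{i_*}$. This writes $e_{i_*}$ as such a derivative plus $O(K^{-m})$, and we keep the latter as an error.

We obtain $\bar q=O(\sigma/\varepsilon)=O(\la^{-3/2})$. Finally, add to $\bar q$ a combination of the $\varsigma_l$, whose time derivative is absorbed by the multipliers. The linearized circulation, angular momentum and energy are independent combinations of the moments against $1,I,\log I$. Coefficients of size $O(\la^{-2}K^C)$ therefore enforce the rest of (a), and (b).

All unknowns have gained a power of $K$ if $C_1$ is large. By lemma \ref{formal}, the system can be solved up to $O(K^{-m})$.

\emph{The multipliers are negligible.} Let $u=\bar u-\mathbf c+w$, and return to the undilated variables. Outside the vortex, $u-\overline W$ consists of multipoles of order greater than $n$, and of negligible terms. Correct the circulation exactly by a negligible multiple of $\varsigma_0$, and cut off the stream function of $u-\overline W$ near $|z|=K/2$. By (b) and lemma \ref{cascade}(i), the angular momentum and the energy are as claimed.

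The multiplier $\mu_0$ measures the rate of change of the circulation, which is $O(K\epsilon)$ by consistency. Put $\epsilon'=K^C(\epsilon+K^{-n}+K^{-m/2})$. For a suitable pressure,
\[
\E(u,p)=-(\curl u)\,J\mathbf c+\mu_1f_1+\mu_2f_2+f_3 .
\]
Here $f_1,f_2$ are compactly supported fields whose curls are the sources $\varsigma_l/(1+g_I)$. The field $f_3$ is the Biot--Savart field of the remaining error in the vorticity equation. We have $|f_3|\lesssim\epsilon'$, by lemma \ref{cascade}(i) and the inequality $\|f\|_\infty^2\lesssim\|f\|_{L^4}\|\na f\|_{L^4}$.

Near $|z|=K$ the force is just $f_3$. Consistency and \eqref{defect} therefore show that the total force, torque and power are $O(K^C\epsilon')$. Here the negligible errors in the angular momentum and energy have negligible time derivatives, since $\bar u$ and $R$ are slow and $w$ contributes only non-stationary integrals.

The total force is $-2\pi(1+o(1))J\mathbf c+O(\la^{-1}K^C|\mu|)$. The torque and the power equal an invertible linear function of $(\mu_1,\mu_2)$, with inverse $O(K^C)$, plus $O(K^C|\mathbf c|+\la^{-1}K^C|\mu|)$. For large $C_1$, it follows that
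\[
|\mathbf c|+|\mu_1|+|\mu_2|\lesssim K^C\epsilon' .
\]
This proves the bound on $\E(u,p)$. The bounds on the material derivatives follow from lemma \ref{cascade}(i) and appendix \ref{app:kernel}. The proofs of lemma \ref{vortex}, proposition \ref{prop} and both theorems are complete.\qed

\appendix
\section{Integral operators along a flow}\label{app:kernel}

Suppose that $\|\na u\|_{N,S}\le S$. The matrix $\na D_u^ju$ is a polynomial in the $D_u^l\na u$, $l\le j$. Hence any two trajectories satisfy
\[
|\pa_t^j(X-X')|\lesssim S^j|X-X'|,\qquad j\le N+1 .
\]
Consider a kernel $k(x,y)$ on a disc of radius $D$, of size $|x-y|^{-1}$. Suppose that a derivative in $x-y$ costs $|x-y|^{-1}$, and that a derivative in $y$ at fixed $x-y$ costs $D^{-1}$. Differentiating in Lagrangian coordinates shows that the corresponding operator has norm $O(D)$ for $\|\cdot\|_{k,S}$, $k\le N$. The disc may move, provided that the $j$-th derivative of its centre relative to the trajectories in it is $O(S^jD)$.

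This applies to the Biot--Savart operator, and to Bogovskii's operator
\[
\cB g(x)=\int g(y)(x-y)\int_1^\infty\varrho_D\big(y+s(x-y)\big)\,s\,ds\,dy,
\]
where $\varrho_D$ is a bump of mass one adapted to the disc. If $g$ is smooth, has mean zero and is supported in the disc, then $\cB g$ is smooth, is supported in the disc, and satisfies $\div\cB g=g$ \cite[Section III.3]{Galdi}. Consequently $\curl J\cB g=g$.

\section{Iteration to finite order}\label{app:formal}

Let $\cS$ be the class of families of smooth functions, indexed by large $K$ and by arbitrary further labels, each of whose derivatives is uniformly bounded. The functions may also depend on auxiliary real parameters, with bounded derivatives in these. A map is \emph{regular} if it sends $\cS$ to $\cS$, acting separately for each value of the parameters. Sums, products, derivatives, smooth compositions and integrals against uniformly integrable weights are regular.

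\begin{lem}\label{formal}
Let $c>0$, and let $F=(F_1,\dots,F_p)$ have the form
\[
F_i(U)=F_i^0(U_1,\dots,U_{i-1})+K^{-c}F_i^1(U),
\]
with $F_i^0$ and $F_i^1$ regular. For each $N'$, a fixed number of iterations of $F$ gives $U\in\cS$ with $U-F(U)\in K^{-N'}\cS$. This $U$ is a regular function of any data on which $F$ depends regularly.
\end{lem}

\begin{proof}
Suppose that $U-U'\in K^{-a}\cS$ and that $\Phi$ is regular. The family $\Phi(U'+zK^a(U-U'))$, $0\le z\le1$, lies in $\cS$. Integrating its $z$-derivative over $[0,K^{-a}]$ gives $\Phi(U)-\Phi(U')\in K^{-a}\cS$. By the triangular form, every $p$ iterations therefore reduce the difference of consecutive iterates by $K^{-c}$. A finite composition of regular maps is regular.
\end{proof}

\end{document}
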